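\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\sR}{{}^*\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[A uniform bound for unlikely intersections]{A uniform bound for unlikely intersections on subvarieties of abelian varieties}
\author{Claude}
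\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a uniform bound for the number of non-anomalous points of a subvariety of an abelian variety which lie in a subgroup of large codimension, up to a group of finite rank and a point of small height. The bound holds in every dimension, involves only degrees and the rank, and contains the uniform Manin--Mumford, Mordell--Lang and Bogomolov bounds for points outside cosets. The proof combines a gap principle for real homomorphisms with Faltings' product theorem, applied at several scales of height.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Raynaud \cite{Ra}, the torsion points of an abelian variety $A$ are Zariski dense in an irreducible subvariety only if it is a torsion coset. Zilber \cite{Zi} and Pink \cite{Pi} predicted a similar behaviour for all the subgroups which are too small to be expected to meet the subvariety (see \cite{BMZ} for tori). Let $A^{[r]}$ be the union of the algebraic subgroups of $A$ of codimension at least $r$.

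\begin{conjecture}[Zilber--Pink]
If an irreducible subvariety $X$ of $A$ lies in no proper algebraic subgroup, then $X\cap A^{[\dim X+1]}$ is not Zariski dense in $X$.
\end{conjecture}

\noindent
A proof over $\Qb$ was recently given in the preprint \cite{OAI}. It deals with one abelian variety at a time. Our purpose is to count unlikely intersections uniformly, when both $A$ and $X$ vary.

\subsection{Uniform bounds for torsion points}

Let $g=\dim A$. For a fixed abelian variety, the best possible dependence on $X$ in Raynaud's theorem is known.

\begin{theorem}[Galateau--Mart\'inez, \cite{GM}]\label{GM}
If $A$ is defined over a number field and $X$ is cut out by hypersurfaces of degree at most $\delta$, then $X$ contains $O_A(\delta^g)$ maximal torsion cosets.
\end{theorem}

\noindent
The implied constant comes from the Galois action on the torsion of $A$. After the work of Dimitrov, Gao and Habegger \cite{DGH} and of K\"uhne \cite{Ku} on curves, it was shown that the arithmetic of $A$ can be removed altogether.

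\begin{theorem}[Gao--Ge--K\"uhne, \cite{GGK}]\label{GGK}
If $\Gamma\subset A$ is a subgroup of finite rank $\rho$, then $X\cap\Gamma$ is covered by at most $c(g,\deg X)^{1+\rho}$ cosets contained in $X$.
\end{theorem}

\noindent
Ge \cite{Ge} proved that one may also add points of small height to $\Gamma$.

\subsection{Subgroups of positive dimension}

When the torsion is replaced by $A^{[r]}$, the role of the cosets contained in $X$ is played by the following sets.

\begin{definition}
Let $1\le r\le g$. For an abelian subvariety $B$ of $A$, let $Z_B$ be the closed set of points $x\in X$ such that
$$\dim_x \big(X\cap(x+B)\big)\ \ge\ \max\{1,\ r-\codim B\}.$$
The points of the $Z_B$ are called anomalous. We let $X^{(r)}:=X\setminus\bigcup_BZ_B$.
\end{definition}

\noindent
Thus $X^{(g)}$ is the complement of the cosets of positive dimension contained in $X$, and $X^{(\dim X+1)}$ is the set usually denoted by $X^{\mathrm{oa}}$. R\'emond \cite{Re} proved that $X^{(r)}$ is open and that $X^{(r)}\cap(\Gamma+A^{[r]})$ has bounded height; see also \cite{Ha}. Finiteness followed in the CM case, then for powers of elliptic curves \cite{Vi}, and at last in general.

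\begin{theorem}[Habegger--Pila, \cite{HP}]\label{HP}
Over $\Qb$, the set $X^{\mathrm{oa}}\cap A^{[\dim X+1]}$ is finite.
\end{theorem}

\noindent
The estimates that we know for the size of such sets concern special cases, and depend on heights \cite{CVV} or on a prime of good reduction \cite{DP}. Stoll \cite{St} observed that Pink's conjectures, applied to the fibre powers of a family, lead to uniform bounds. These conjectures are open for abelian schemes. Barroero, Capuano, Ge and Tropeano \cite{BCGT} recently proved finiteness for flat subgroup schemes outside a degeneracy locus. That locus, however, fills the fibre powers as soon as $X$ moves while its image in a quotient of $A$ of dimension at least $r$ stays fixed.

\subsection{New bounds for unlikely intersections}

Let $L$ be a symmetric very ample line bundle on $A$, with N\'eron--Tate height $\hat h$. The {\it size} of $\alpha\in\End(A)$ is the integer $\alpha^*L\cdot L^{g-1}$. Let $R_d$ be the ring generated by the endomorphisms of size at most $d$. We denote by $A_d^{[r]}$ the union of the subgroups of codimension at least $r$ which are the common kernel of some elements of $R_d$. The degree of these subgroups is not restricted, and
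$$A_d^{[r]}=A^{[r]}$$
as soon as $R_d$ has finite index in $\End(A)$.

\begin{theorem}\label{main}
For all $g,d\ge1$, there is a real number $c=c(g,d)>0$ with the following property. Let $A$ be an abelian variety of dimension $g$ over $\Qb$ and $X$ a subvariety of $A$, both of degree at most $d$. If $\Gamma\subset A(\Qb)$ is a subgroup of finite rank $\rho$ and $1\le r\le g$, then
$$\Big|X^{(r)}\cap\big(\Gamma+A_d^{[r]}+\{\hat h\le 1/c\}\big)\Big|\ \le\ c^{1+\rho}.$$
The same bound holds for $X^{(r)}\cap(\Gamma+A_d^{[r]})$ over any algebraically closed field of characteristic $0$.
\end{theorem}

\noindent
For $r=g$, this is the bound of Gao, Ge and K\"uhne for the points outside cosets, in the form given by Ge. For $r=\dim X+1$, it makes Theorem \ref{HP} uniform. Here is the simplest instance.

\begin{corollary}\label{elliptic}
Let $E$ be a complex elliptic curve and $X$ an irreducible subvariety of $E^g$. The number of points of $X^{\mathrm{oa}}$ whose coordinates satisfy $\dim X+1$ independent linear relations over $\mathbb Z$ is bounded in terms of $g$ and $\deg X$ only.
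\end{corollary}

\noindent
In dimension one, no point has to be removed.

\begin{corollary}\label{curves}
Let $C\subset A$ be an irreducible curve lying in no proper algebraic subgroup. If $A$ and $C$ have degree at most $d$, then $|C\cap A_d^{[2]}|$ is bounded in terms of $g$ and $d$.
\end{corollary}

\noindent
{\it Remark.} Even for a single $\alpha\in R_d$ with $\dim\alpha(A)\ge r$, Theorem \ref{main} bounds the number of $x\in X^{(r)}$ such that $\alpha(x)$ is torsion independently of $\alpha$. Theorems \ref{GM} and \ref{GGK}, applied to $\alpha(X)$, give bounds which grow with its degree.

\medskip

Following R\'emond, Habegger and Viada, we use compactness to assume that all the subgroups involved are close to the kernel of one real homomorphism $\theta$. The main difficulty is that $\theta$ may factor through a quotient in which the image of $X$ has a much smaller height than $X$. The error made by replacing a subgroup with $\ker\theta$ is then not negligible. We keep this error, sort its terms according to the heights of the images of $X$, and treat each of them as a separate variable in the method of Vojta \cite{Vo} and Faltings \cite{Fa}.

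For a fixed abelian variety, the separation of scales, the device of repeating the small coordinates in the large factors, and the use of arithmetic positivity together with the product theorem appear in \cite{OAI}; see also \cite{BDK}. There, points of bounded height are controlled through their fields of definition, which is not possible when $A$ varies. We use instead a gap principle for real homomorphisms, modelled on \cite{DGH,Ku,GGK}, and a count of the subvarieties produced by the product theorem. No result of \cite{OAI}, \cite{BDK} or \cite{GGK} is assumed.

The next section contains the geometric lemmas. In the third one, we set up heights in an ultraproduct and construct an auxiliary polynomial. The gap principle is proved in the fourth section. In the last one, we prove Theorem \ref{main} and its corollaries, and we discuss their limits.

\subsection*{Conventions}
Ground fields are algebraically closed of characteristic $0$, except for number fields of definition. Subvarieties are closed, and their degree is the sum of the degrees of their components. Every abelian variety carries a symmetric very ample line bundle, and products carry the product bundle. We write $\Hom(A,A')_\RR$ for $\Hom(A,A')\otimes\RR$. Tangent spaces of subvarieties are viewed in $\Lie A$ by translation.

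\section{Geometric preliminaries}

We gather here the positivity statements needed in the sequel, and a form of the product theorem. In the first two subsections, varieties are complex unless stated otherwise.

\subsection{Classical facts on abelian varieties}\label{forms}

A {\it form} on $A$ is an element $q$ of $\mathrm{NS}(A)\otimes\RR$. It is {\it rational} if it lies in $\mathrm{NS}(A)\otimes\QQ$, and we then represent it by a symmetric $\QQ$-line bundle. A form defines a hermitian form on $\Lie A$. Over $\Qb$, it also defines a N\'eron--Tate quadratic form $x\mapsto q(x)$ on $A(\Qb)\otimes\RR$. We write $q\ge0$ when $q$ is nef, in which case both are nonnegative. The polarization is written $U$ or $|x|^2$, so that $|\theta x|^2$ is a form for each $\theta\in\Hom(A,A')_\RR$.

Let $X\subset A$ be irreducible of dimension $N$, and $q_1,\dots,q_N\ge0$. The number $q_1\cdots q_N\cdot X$ is the integral of a product of semipositive $(1,1)$-forms. Hence it is nonnegative, and it vanishes if the sum of some $l$ of the $q_i$ has rank less than $l$ on the general tangent space of $X$. Conversely, $q^lU^{N-l}\cdot X>0$ if $q\ge0$ has rank at least $l$ there.

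For a form $q$ on a product $\prod_jA_j$ and positive weights $T=(T_j)$, we let
$$q_T\big((x_j)_j\big):=q\big((T_j^{-1/2}x_j)_j\big).$$
Multiplication by an integer $l$ acts on the class of a subvariety $X_j$ by $l^{2\dim X_j}$. It follows that, for $X=\prod_jX_j$,
\begin{equation}\label{homog}
q_{1,T}\cdots q_{N,T}\cdot X=\Pi\,(q_1\cdots q_N\cdot X),\qquad\text{where }\ \Pi:=\prod_jT_j^{-\dim X_j}.
\end{equation}

\subsection{Free subvarieties}

\begin{definition}
Let $\theta\in\Hom(A,A')_\RR$. An irreducible subvariety $V\subset A$ of positive dimension is $\theta$-free if, for each $w\in\Lie A'$, the tangent space at a general point of $V$ contains no $\xi\neq0$ with $\theta\xi\in\CC w$.
\end{definition}

\noindent
In other words, $\theta$ is injective on the general tangent space, and the spaces $\theta T_xV$, for $x$ in any non-empty open subset of the smooth locus, have intersection $0$. Such a variety has a finite stabilizer. If $\theta=\theta'\circ f$ for a homomorphism $f$, then $f$ is generically finite on $V$ and $f(V)$ is $\theta'$-free.

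\begin{lemma}\label{numerical}
Let $m>\dim V>0$. Then $V$ is $\theta$-free if and only if the form $\sum_{i}|\theta(x_i-x_1)|^2$ has positive top self-intersection on $V^m$. In particular, freeness is preserved by automorphisms of $\CC$ and in connected flat families with integral fibres.
\end{lemma}
\begin{proof}
The kernel of this form at $(x_i)$ consists of the tuples $(\xi_i)$ for which all the $\theta\xi_i$ are equal. If $V$ is free, we can choose general points $x_i$ successively so that $\bigcap_i\theta T_{x_i}V=0$, and the kernel is zero. If freeness fails for $w$, each general $T_{x_i}V$ contains some $\xi_i\ne0$ with $\theta\xi_i\in\CC w$. Either one of the $\theta\xi_i$ is zero, or we can rescale them all to $w$. In both cases the kernel is not zero.
\end{proof}

Free subvarieties are provided by a theorem of Ax (\cite{Ax}, Theorem 1), which was put to a similar use in \cite{Re,Ha}. Let $E\subset\Lie A$ be a linear subspace and $W'$ the Zariski closure of an irreducible germ of analytic curve through $0$ in $\exp E$. Ax's theorem states that the abelian subvariety $B$ generated by $W'$ satisfies
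\begin{equation}\label{ax}
\dim B\le\dim W'+\dim E-1.
\end{equation}

\begin{lemma}\label{axfree}
Let $\theta\in\End(A)_\RR$ have rank at least $r$ on $\Lie A$. Every irreducible $W\subset X$ of positive dimension which meets $X^{(r)}$ is $\theta$-free.
\end{lemma}
\begin{proof}
Suppose that freeness fails for $w$. The space $E=\theta^{-1}(\CC w)$ has dimension at most $g-r+1$. The $Z_B$ are countable in number and none of them contains $W$, so a very general $x\in W$ is not anomalous. By the constant rank theorem, $W\cap(x+\exp E)$ contains a germ of curve through $x$. By \eqref{ax}, its Zariski closure lies in a coset $x+B$ and has dimension at least $r-\codim B$. So $x\in Z_B$, a contradiction.
\end{proof}

The next lemma says that a factor of bounded dimension cannot absorb many free factors.

\begin{lemma}\label{absorb}
Let $\theta\in\Hom(A,A')_\RR$ and let $X_1,\dots,X_m\subset A$ be $\theta$-free. Let $Y$ be an irreducible subvariety of an abelian variety $A''$, and $\Psi_1,\dots,\Psi_m\in\Hom(A'',A')_\RR$. On $X_1\times\dots\times X_m\times Y$, of dimension $N$, consider
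$$q=\sum_i|\ell_i-\ell_1|^2,\qquad \ell_i=\theta x_i+\Psi_iu.$$
If $m>\dim Y+\dim A'$, there are an index $i$ and a rational $c>0$ such that
$$(q+\eta U)^N>N\,(q+\eta U)^{N-1}\cdot c|x_i|^2\qquad\text{for all }0<\eta\le1.$$
\end{lemma}
\begin{proof}
At a smooth point $(x,u)$, put $E_0=T_uY\oplus\Lie A'$ and
$$E_i=\{(\zeta,w)\in E_{i-1}\ :\ w-\Psi_i\zeta\in\theta T_{x_i}X_i\}.$$
The dimensions of these spaces are constant on a dense open set. As $m>\dim E_0$, there is an index $i$ such that $E_i=E_{i-1}$ on this set. But $E_{i-1}$ does not depend on $x_i$ and $X_i$ is free, so $w-\Psi_i\zeta$ vanishes on $E_{i-1}$.

If $(\xi,\zeta)$ is in the kernel of $q$ and $w$ is the common value of the $\ell_j(\xi,\zeta)$, then $(\zeta,w)\in E_m$. Thus $\theta\xi_i=0$, and $\xi_i=0$. So $q$ and $q+|x_i|^2$ have the same generic rank, say $N-e$. By \S\ref{forms}, $q^{N-e}U^e>0$, while $q^{N-1-l}U^l|x_i|^2=0$ for $l<e$. The left-hand side is therefore at least a positive multiple of $\eta^e$, and $(q+\eta U)^{N-1}|x_i|^2$ is at most a multiple of $\eta^e$.
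\end{proof}

\subsection{The product theorem}

Let $F\neq0$ be a polynomial over $\Qb$ of multidegree $(\delta_1,\dots,\delta_m)$ on $\PP^{a_1}\times\dots\times\PP^{a_m}$, with $m\ge2$. Its {\it index} at a point is the least weighted order $\sum_j|\alpha_j|/\delta_j$ of a derivative $\partial^\alpha F$ which does not vanish there. The height of a subvariety is that of its Chow form.

\begin{theorem}[Faltings]\label{product}
For $0<\sigma\le1$, there is $C=C(a_1,\dots,a_m,\sigma)$ with the following property. If $\delta_j\ge C\delta_{j+1}$ for $j<m$, the points where $F$ has index at least $\sigma$ are covered by at most $C$ proper subvarieties $Z=Z_1\times\dots\times Z_m$ such that
$$\deg Z_j\le C,\qquad \delta_j\,h(Z_j)\le C\big(h(F)+\delta_1\big).$$
\end{theorem}
\begin{proof}
Let $a=\sum a_j$ and $\varepsilon=\sigma/(a+1)$. For $0\le l\le a$, let $Z(l)$ be the proper closed set where the index exceeds $l\varepsilon$. For reasons of dimension, a point of index at least $\sigma$ lies on a common component $Z$ of some $Z(l)$ and $Z(l+1)$. Such a component is a product satisfying the two inequalities (\cite{Fa}, Theorems 3.1 and 3.3; see \cite{Ev} for explicit constants).

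It remains to count these components. Fix $l$ and the codimensions $c_j$ of the $Z_j$, with sum $c$. The derivatives of weighted order at most $l\varepsilon$ define a scheme supported on $Z(l)$, and they have index greater than $\varepsilon$ along $Z$. Counting monomials in normal coordinates, we see that this scheme has length at least $\varepsilon^c\prod_j\delta_j^{c_j}/c!$ along $Z$. By B\'ezout's inequality (\cite{Fa}, Proposition 2.3), the sum of these lengths is at most $c!\prod_j\delta_j^{c_j}$. So there are at most $c!^2\varepsilon^{-c}$ such components.
\end{proof}

\section{Heights at several scales}

We will argue by contradiction, from a sequence of counterexamples. An ultraproduct is a convenient way to compare the orders of growth of the heights along this sequence; see \cite{Hu} for a related point of view.

\subsection{The ultraproduct}\label{ultra}

Fix a non-principal ultrafilter on $\mathbb N$. Let $\Omega$ and $\sR$ be the ultrapowers of $\Qb$ and $\RR$. An {\it internal} object is a sequence of ordinary objects, and a statement about it means that the statement holds for almost every index. Varieties and morphisms over $\Omega$ are the internal ones of bounded degree. The field $\Omega$ is algebraically closed and has the cardinality of $\CC$. We fix a $\Qb$-isomorphism $\Omega\simeq\CC$, which allows us to apply the previous section over $\Omega$.

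For $t,t'\in\sR$, we write $t=O(t')$ if $|t|\le Ct'$ for some $C\in\RR$, and $t=o(t')$ if $|t|\le\varepsilon t'$ for all real $\varepsilon>0$. The words {\it real}, {\it rational} and {\it finite} keep their ordinary meaning. The Weil height extends to $h:\Omega\to\sR$. The sets
$$\Omega_t=\{x:\ h(x)=O(t)\}\quad\text{for }1=O(t),\qquad \Omega_t^-=\{x:\ h(x)=o(t)\}\quad\text{for }1=o(t),$$
are algebraically closed subfields of $\Omega$. A subvariety of projective space is defined over one of them exactly when its height is $O(t)$, respectively $o(t)$. Homomorphisms between abelian varieties are defined over every algebraically closed field of definition.

The places $v$ of a number field $K$ have weights $n_v=[K_v:\QQ_v]/[K:\QQ]$. An {\it adelic constant of size $t$} is an internal family $(C_v)$ of numbers $C_v\ge1$ with $\sum_vn_v\log C_v=O(t)$. For instance, $\max\{|x|_v,|x|_v^{-1}\}$ is one for $x\in\Omega_t^\times$. By the Nullstellensatz, the metrics attached to two finite generating families of sections of a line bundle, on a projective variety over $\Omega_t$, agree up to an adelic constant of size $t$.

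Let $G$ be an abelian variety over $\Omega_H$. By Tate's limit argument, the canonical metric of its polarization and the standard metric of a projective embedding over $\Omega_H$ agree up to an adelic constant of size $H$. So for $t\ge H$, a point $x$ lies in $G(\Omega_t)$ if and only if $|x|^2=O(t)$, and a subvariety defined over $\Omega_t$ has canonical height $O(t)$.

\subsection{Arithmetic intersection numbers}\label{arith}

We use adelic line bundles on projective varieties \cite{Zh95} and on quasi-projective varieties \cite{YZ} over number fields, with absolute normalizations. A rational form $q$ has a canonical adelic metric $\bar q$, which is linear in $q$, gives the height $q(x)$, and is nef if $q\ge0$. Intersection numbers of nef bundles are nonnegative. We extend them to real forms by multilinearity. A number $\kappa$ also denotes the trivial bundle with constant height $\kappa$; it is nef if $\kappa\ge0$.

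\begin{theorem}[Yuan, \cite{Yu}; Yuan--Zhang, \cite{YZ}, \S5.2]\label{siu}
Let $\bar M_1$ and $\bar M_2$ be nef adelic line bundles on an irreducible quasi-projective variety of dimension $N$. If
$$\bar M_1^{N+1}>(N+1)\,\bar M_1^N\bar M_2,$$
a positive multiple of $\bar M_1-\bar M_2$ has a non-zero section of norm at most $1$ at all places. In particular, $h_{\bar M_1}\ge h_{\bar M_2}$ on a dense open set.
\end{theorem}

\noindent
The last assertion remains true if $\bar M_1$ is the sum of a nef bundle and of $\bar q$, for a real form $q\ge0$. Indeed, for a small rational $\eta>0$, we can replace $q$ by a rational form between $q$ and $q+\eta U$, and add $\eta\bar U$ to $\bar M_2$.

The {\it essential minimum} $\mu(q,X)$ is the infimum of the $\mu$ for which $\{q(x)\le\mu\}$ is dense in $X$. Zhang's inequality (\cite{Zh95}, Theorem 1.10), applied to ample rational forms decreasing to $q\ge0$, gives
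\begin{equation}\label{zhang}
\bar q^{\,N+1}\cdot X\ \ge\ \mu(q,X)\,(q^N\cdot X),\qquad N=\dim X.
\end{equation}

\subsection{The auxiliary polynomial}

Let $G$ be an abelian variety over $\Omega_H$, with $H\ge1$. Consider finitely many irreducible subvarieties $X_j$ of powers of $G$, of dimensions $a_j>0$, with finite linear projections $\pi_j:X_j\to\PP^{a_j}$. We assume that $X_j$ and $\pi_j$ are defined over $\Omega_{h_j}$, and we fix weights $T_j$ with
$$H\le h_j=O(T_j).$$
Weights will only matter up to a factor $1+o(1)$, so we always take them to be squares of internal rational numbers. Let $X=\prod X_j$ and $\pi=\prod\pi_j$.

\begin{proposition}\label{machine}
Let $q$ be a rational form on the product of the ambient varieties, and $\kappa=O(1)$. Suppose that, for an internal integer $k>0$, the bundle $k(\bar q_T+\kappa)$ has a non-zero section $s$ on $X$ of norm at most $1$. After replacing $k$ by a multiple, there is an internal polynomial $F\ne0$ on $\prod\PP^{a_j}$ such that:
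\begin{enumerate}
\item[(i)] $F$ has multidegree $\delta_j=C_0k/T_j$, with $C_0>0$ real;
\item[(ii)] $h(F)=O\big(k|\kappa|+k\sum_jh_j/T_j\big)$;
\item[(iii)] if $\pi$ is \'etale at $x\in\prod X_j(\Omega_{T_j})$ and $q_T(x)+\kappa\le-\varepsilon$ for a real $\varepsilon>0$, the index of $F$ at $\pi(x)$ is not $o(1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $x$ be as in (iii). We first show that $s$ vanishes to high order at $x$.

The rational forms on a power of $G$ are spanned by finitely many $|\lambda_\nu x|^2$, where the $\lambda_\nu$ are homomorphisms to $G$. So $q_T=\sum_\nu c_\nu|\lambda_\nu x|^2$, with $c_\nu=O(1/H)$. For an ordinary integer $l\ge1$, let $f_\nu$ be $[l]\circ\lambda_\nu$ followed by the projective embedding of $G$. Replacing $s$ by a power, we identify $kq_T$ with
$$\sum_\nu (kc_\nu/l^2)\,f_\nu^*\mathcal O(1).$$
The standard metric of $\mathcal O(1)$ gives a second metric $\|\cdot\|'$ on this bundle. By \S\ref{ultra}, the weighted sum over all places of its logarithmic distance to the canonical metric is $O(k/l^2)$, with a constant independent of $l$.

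Take affine coordinates $z_j$ on $\PP^{a_j}$ centred at $\pi_j(x_j)$. We claim that there are adelic constants $R_j$ of size $T_j$ with the following property. At each place $v$, the local inverse of $\pi$ converges on the polydisc $|z_j|_v<1/R_{j,v}$. On the image of this polydisc under each $f_\nu$, some homogeneous coordinate has norm $1$ if $v$ is finite, and norm in $[1/2,1]$ otherwise.

Indeed, $f_\nu$ is given by finitely many tuples of polynomials over $\Omega_H$ without common zero. By the Nullstellensatz, the condition on $f_\nu$ holds at all points whose components are within distance $1/C_v$ of those of $x$, for an adelic constant $(C_v)$ of size $H$. Moreover, $X_j$ is given near $x_j$ by equations over $\Omega_{T_j}$ whose Jacobian determinant relative to $\pi_j$ is a non-zero element of $\Omega_{T_j}$. The implicit function theorem yields a radius on which the inverse converges and stays within distance $1/C_v$ of $x_j$. The inverse of this radius is bounded by a monomial in $C_v$, the local sizes of the coefficients and of the inverse Jacobian, and a real constant at infinite places. This proves the claim.

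Let $s_\alpha$ be a non-zero Taylor coefficient of $s$ at $x$ for which $w=\sum_jT_j|\alpha_j|$ is minimal. It is a well-defined element of the fibre of $kq_T$ at $x$. We trivialize the bundle on each polydisc by the coordinates just found. Cauchy's inequality gives
$$\log\|s_\alpha\|'_v\le\log\sup\|s\|'_v+\sum_j|\alpha_j|\log R_{j,v}+O(k/l^2),$$
where the last term occurs only at infinite places. We sum over $v$ and use the product formula:
$$-k\,q_T(x)\le k\kappa+O(k/l^2)+C_l\,w,$$
with $C_l$ real. For $l$ large, we obtain $w\ge\varepsilon k/(2C_l)$.

We now construct $F$, independently of $x$. Choose an integer $C$ such that $CU-q$ is ample. After replacing $k$ by a multiple, Theorem \ref{siu} with $\bar M_2=0$ provides a section $s'\neq0$ of $k(CU-q)_T$ on $X$ with $\sum_vn_v\log\sup\|s'\|_v\le k/T_1$. Then $ss'$ is a section of $\pi^*\mathcal O\big((Ck/T_j)_j\big)$. Let $F$ be its norm under the finite map $\pi$. It satisfies (i) with $C_0=C\deg\pi$.

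On $X_j$, the canonical metric and the metric pulled back by $\pi_j$ agree up to an adelic constant of size $h_j$. This bounds $\sum_vn_v\log\sup\|F\|_v$, and hence $h(F)$, as in (ii). Finally, since $\pi$ is \'etale at $x$, the section $ss'$ divides $\pi^*F$ in the completed local ring at $x$. So the index of $F$ at $\pi(x)$ is at least $w/(C_0k)$, which proves (iii).
\end{proof}

\section{A gap principle for real homomorphisms}

In this section, $A$ is an abelian variety over $\Omega$ and $V\subset A$ is $\theta$-free. We assume that $V-V$ generates $A$, and that $\theta$ kills no non-zero abelian subvariety. Replacing $\theta$ by the square root of $\theta^\dagger\theta$, where $\dagger$ is the adjoint for the polarizations, we may take $\theta\in\End(A)_\RR$.

With its polarization and its endomorphisms, $A$ is the fibre at a generic point of an abelian scheme $\cA\to S_0$, where $S_0$ is a $\Qb$-variety which is quasi-finite over a moduli space of polarized abelian varieties. For $Q\in V$, let $s(Q)$ be the point defined by $V-Q$ in the Hilbert scheme of $\cA/S_0$. We fix a Weil height on the relevant quasi-projective part of this scheme, and we set
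$$t(Q):=1+h(s(Q)).$$
The pair $(A,V-Q)$ is defined over $\Omega_t$ if and only if $t(Q)=O(t)$.

\begin{proposition}\label{gap}
There is a dense open subset of $V$ whose points $Q$ have the following property. If $\mu\in\sR$ and the set $\{x\in V(\Omega):|\theta(x-Q)|^2\le\mu\}$ is Zariski dense, then $t(Q)=O(\mu)$.
\end{proposition}

\subsection{Non-degeneracy}

Let $S$ be a smooth dense open subset of the smallest $\Qb$-variety containing all the $s(Q)$, and $\cV\subset\cA\times_{S_0}S$ the universal family. We shrink $S$ so that the fibres $\cV_s$ are integral and smooth at $0$. By Lemma \ref{numerical}, they are all $\theta$-free. A point of $S(\CC)$ is {\it generic} if it lies in no proper $\Qb$-subvariety. Such a point is conjugate to some $s(Q)$, so its fibre satisfies all our assumptions on $(A,V,\theta)$.

Locally on $S(\CC)$, the abelian scheme is a product of the base with a real torus $H_1(\RR)/H_1(\mathbb Z)$. Let $b$ be the projection to this torus. The {\it Betti form} attached to $|\theta x|^2$ is a smooth semipositive $(1,1)$-form on the total space, with kernel $\ker(\theta\circ db)$; see \cite{DGH}, \S2. We write $\cV^m$ for the fibre power over $S$.

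\begin{lemma}\label{betti}
For $m$ large, the Betti form of $\sum_{i\le m}|\theta x_i|^2$ is positive definite at some smooth point of $\cV^m(\CC)$.
\end{lemma}
\begin{proof}
Let $\cV^\circ\subset\cV(\CC)$ be the open set where $\cV\to S$ is smooth and $\theta$ is injective on the vertical tangent space. We work over the open set of $s\in S(\CC)$ such that $0\in\cV_s^\circ$. It contains $s(Q)$ for general $Q$. For $x\in\cV^\circ_s$, the kernel of $\theta\circ db$ on $T_x\cV$ maps injectively to a subspace $R_x$ of $T_sS$. We must show that some finite intersection $R_{x_1}\cap\dots\cap R_{x_m}$ is zero.

Suppose not, and choose $s$ and the $x_i$ so that its dimension is minimal. Extend the $x_i$ to local analytic sections. By minimality, the intersection is a real analytic subbundle of $TS$ near $s$, and it is contained in every $R_x$. A nowhere vanishing real analytic section of this bundle therefore lifts to a vector field on $\cV^\circ$, killed by $\theta\circ db$ and tangent to the zero section.

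Let $u\mapsto s_u$ be an injective integral curve with $s_0$ generic. By analyticity, all but countably many $s_u$ are generic. Denote the fibres by $(A_u,V_u)$. The flow gives diffeomorphisms of germs $\Phi_u:(V_0,0)\to(V_u,0)$ which preserve $\theta b$. So the germ
$$M=\theta b(V_u,0)\ \subset\ \mathfrak h:=\theta H_1(\RR)$$
does not depend on $u$. It is a complex submanifold for each of the complex structures $J_u$ induced on $\mathfrak h$ by $A_u$. Its tangent spaces span $\mathfrak h$, since $V_0$ generates $A_0$. Their intersection is $0$, since $V_0$ is free.

We claim that $J_u$ is constant. Fix $u$. The derivative $\dot J$ is $J_u$-antilinear and preserves each $T_yM$. Let $\xi_1,\dots,\xi_a$ be a holomorphic frame of $TM$. The function
$$\dot J\xi_i(y')\wedge\xi_1(y)\wedge\dots\wedge\xi_a(y)$$
is holomorphic in $y$, antiholomorphic in $y'$, and zero for $y=y'$. Hence it vanishes identically. So $\dot J\xi_i(y')$ lies in all the $T_yM$, and is zero. This gives $\dot J=0$. In particular, $\Phi_u$ is holomorphic.

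For $x\in V_u^\circ$, let $M_x\subset\mathfrak h$ be the germ at $0$ of $\theta\log(V_u-x)$. Each jet of $M_x$ depends algebraically on $x$. So the condition $M_x=M_{x'}$ defines a Zariski closed subset of $V_0^\circ\times V_u^\circ$, which contains the graph of $\Phi_u$. Its fibres over $V_0^\circ$ are finite. Indeed, a curve in a fibre would make $M_x$ invariant under a non-constant family of translations, whose derivative would lie in all the tangent spaces of $M_x$. It follows that the Zariski closure $W\subset A_0\times A_u$ of the graph has dimension $\dim V$.

The tangent spaces of $W$ thus lie in $\{(\xi,\xi'):\theta\xi=\theta\xi'\}$, and so does the Lie algebra of the abelian subvariety $B$ generated by $W$. If $s_u$ is generic, our assumptions show that both projections of $B$ are isogenies. Then $V_u$ is the image of a component of the preimage of $V_0$ in $B$. This leaves countably many possibilities for $(A_u,V_u)$, and hence for $s_u$. This is absurd.
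\end{proof}

\subsection{The height inequality}

By \cite{YZ}, \S6.1, rational forms on an abelian scheme have canonical adelic extensions. These are nef for $q\ge0$, give the fibrewise N\'eron--Tate heights, and have the Betti forms as curvatures. Their geometric top self-intersection on a subvariety is the integral of the top power of the Betti form (\cite{YZ}, \S5.4). We compare two such measures, as in \cite{Ul,Zh98,Ku}.

\begin{proof}[Proof of Proposition \ref{gap}]
Take $m>\dim V$ as in Lemma \ref{betti}. Let $Z$ be the smooth locus of $\cV^{2m}$, of dimension $N$, and
$$q_1=\sum_{i\le m}|\theta x_i|^2+\sum_{i\le m}|\theta x'_i|^2,\qquad q_2=\sum_{i\le m}|\theta x_i|^2+\sum_{i\le m}|\theta(x'_i-x'_1)|^2.$$
Let $x$ be the point found in the proof of the lemma. By Lemma \ref{numerical}, both Betti forms are positive definite at $(x,x')$ for general $x'$. So $q_1^N>0$ and $q_2^N>0$. At $(x,0)$, the first form is positive definite and the second is degenerate. The associated probability measures $\nu_1,\nu_2$ on $Z(\CC)$ are therefore distinct.

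Choose a smooth function $f$, constant outside a compact set, such that $\int f\,d\nu_1>0>\int f\,d\nu_2$. Let $\bar O(f)$ be the trivial bundle metrized by $f$ at one complex place of a totally imaginary field of definition. For a small $\eta>0$, the bundles $\bar F_1=\bar O(f)-\eta$ and $\bar F_2=-\bar O(f)-\eta$ satisfy $\bar q_i^N\bar F_i>0$. Write $\bar F_i=\bar F_i^+-\bar F_i^-$ with $\bar F_i^\pm$ nef. The quantity
$$(\bar q_i+\lambda\bar F_i^+)^{N+1}-(N+1)(\bar q_i+\lambda\bar F_i^+)^N\lambda\bar F_i^-=\bar q_i^{N+1}+(N+1)\lambda\,\bar q_i^N\bar F_i+O(\lambda^2)$$
is positive for a small rational $\lambda>0$. By Theorem \ref{siu}, $q_i+\lambda h_{\bar F_i}\ge0$ on a dense open set. Adding the two inequalities gives $q_1+q_2\ge2\lambda\eta$. As $q_2$ is at most a multiple of $q_1$, the height $q_1$ is bounded below on this set by a positive constant.

Next, let $\bar M$ be a nef bundle giving the height on $S$. For a small rational $c>0$, we have $q_1^N>Nc\,q_1^{N-1}M$. Theorem \ref{siu} then applies to $\bar q_1+\kappa$ and $c\bar M$ when the real number $\kappa$ is large, and gives $q_1+\kappa\ge c\,h(s)$ generically. Altogether, there is a real $c'>0$ such that
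$$q_1\ge c'\,(1+h(s))$$
on a dense open subset $Z'$ of $Z$. This holds for $\Qb$-points, and hence for $\Omega$-points.

For $Q$ in a dense open subset of $V$, the fibre $(V-Q)^{2m}$ over $s(Q)$ meets $Z'$. If the set in the statement is dense, this intersection contains a point with $q_1\le2m\mu$. Hence $t(Q)=O(\mu)$.
\end{proof}

\section{Bounding the unlikely intersections}

We will prove the following slightly stronger statement.

\begin{theorem}\label{precise}
Theorem \ref{main} holds with $X^{(r)}$ replaced by $X\setminus\bigcup_{\deg B\le c}Z_B$.
\end{theorem}

\noindent
Suppose that this fails over $\Qb$ for some $g$, $d$ and $r$. Taking a counterexample for each $c=n$, we obtain $X\subset A$ over $\Omega$, an internal group $\Gamma$ of internal rank $\rho$, and an internal set $\Sigma\subset X(\Omega)$, given by a sequence of finite sets. Every abelian subvariety of $A$ has bounded degree, so $\Sigma\subset X^{(r)}$.

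Call an internal subset of $\Sigma$ {\it large} if it has more than $C^{1+\rho}$ elements for every real $C$. The set $\Sigma$ is large. We will often replace it by a large subset, using the following principle.

\begin{lemma}\label{pigeon}
Let $f$ be an internal map from a large set to a euclidean space of dimension $O(1+\rho)$, with $|f(P)|=O(1)$ for each $P$. On a large subset, $|f(P)-f(P')|=o(1)$.
\end{lemma}
\begin{proof}
The maximum of $|f|$ is attained, so it is $O(1)$. Write the cardinality of the set as $n^{1+\rho}$, with $1=o(n)$. The image is covered by $(\log n)^{O(1+\rho)}$ balls of radius $1/\log n$, and one of them has a large preimage.
\end{proof}

\subsection{The limit homomorphism}

Endomorphisms of size at most $d$ have graphs of bounded degree. So the internal ring $R_d$ consists of combinations of a basis of $\End(A)$ with internal integer coefficients.

For $P\in\Sigma$, let $\alpha_i\in R_d$ define the subgroup attached to $P$. Let $\varphi_P$ be the orthogonal projector onto the image of $\sum\alpha_i^\dagger\alpha_i$. It is a polynomial without constant term in this sum, so it lies in $\End(A)\otimes\sR$ and kills the subgroup. It has norm $1$ and rank at least $r$. The vector $\varphi_P(P)$ is at distance $o(1)$ from the span $\Lambda$ of $\End(A)\Gamma$, which has dimension $O(1+\rho)$.

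By Lemma \ref{pigeon}, we may assume that $\varphi_P=\theta+o(1)$ for a fixed projector $\theta\in\End(A)_\RR$. The rank of a projector is its trace, so $\theta$ has rank at least $r$. Lemma \ref{axfree} gives:
\begin{equation}\label{free}
\text{\it every irreducible $W\subset X$ meeting $\Sigma$, with $\dim W>0$, is $\theta$-free.}
\end{equation}

Let $V\subset X$ be a minimal closed subset whose intersection with $\Sigma$ is large, and replace $\Sigma$ by this intersection. Then $V$ is irreducible, of dimension $a>0$. Every large set is dense in $V$, and remains large when a proper closed subset of $V$ is removed. We may translate $V$ and $\Sigma$ by a point, at the cost of adding finitely many generators to $\Lambda$. So we assume that $V$ lies in the abelian subvariety $A'$ generated by $V-V$, and we restrict $\varphi_P$ and $\theta$ to $A'$.

Let $p:A'\to G$ be the quotient by the largest abelian subvariety killed by $\theta$. Then $\theta$ factors through $G$; we use the same letter for the induced map. There is a homomorphism from $A$ to some $G^e$ which is finite on the sum of the images of all homomorphisms $G\to A$. We compose $\varphi_P$, $\theta$ and $\Lambda$ with it. This does not change the kernel of $\theta$, so \eqref{free} still holds for subvarieties of $V$. From now on, $\varphi_P$ and $\theta$ take their values in $G^e$.

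The map $V\to V_0:=p(V)$ is generically finite. Let $V_0^\circ$ be a dense open set over which it is finite and \'etale, and assume that $p(\Sigma)\subset V_0^\circ$. The triple $(G,V_0,\theta)$ satisfies the assumptions of the previous section. Choose a point of $V_0^\circ$ where the internal function $t$ is at most twice its infimum on $V_0^\circ$, and call $H$ its value there. We translate $V$ so that $0\in V$ lies above this point. Then $G$ and $V_0$ are defined over $\Omega_H$, we have $0\in V_0^\circ$, and
\begin{equation}\label{minimal}
H=O(t(z))\qquad\text{for all }z\in V_0^\circ.
\end{equation}

\subsection{Sorting the scales}

For $t\ge H$, let $\cH_t$ be the set of $y\in\Hom(A',G)$ such that $(p,y)(V)\subset G^2$ is defined over $\Omega_t$. If $y,y'\in\cH_t$, then $(p,y,y')(V)$ is a component of the fibre product of $(p,y)(V)$ and $(p,y')(V)$ over $V_0$, so it is defined over $\Omega_t$. Thus $\cH_t$ is a subgroup. It is saturated, and it contains $\End(G)\,p$.

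As $t$ grows, only finitely many subgroups occur. They appear at scales
$$H=H_0,\ H_1,\ H_2,\ \dots,\qquad\text{with }H_{j}=o(H_{j+1}).$$
Choose a basis of $\Hom(A',G)$ adapted to this filtration, and let $y_j$ be the tuple of the basis elements which appear at scale $H_j$. For $j\ge1$, a non-zero integer combination of the components of $y_j$ lies in $\cH_t$ only if $H_j=O(t)$.

For $P\in\Sigma$, put
$$\tau(P):=H+|p(P)|^2.$$
The fibre of $(p,y_j)(V)$ over $p(P)$ is finite. Hence
\begin{equation}\label{yj}
|y_j(P)|^2=O(\tau(P)+H_j).
\end{equation}

\begin{lemma}\label{relation}
After shrinking $\Sigma$, there are a real number $\psi_0$ and real matrices $\psi_j$ $(j\ge1)$, not all zero, such that the vectors
$$\frac{\psi_0\,\theta p(P)}{\sqrt{\tau(P)}}+\sum_{j\ge1}\frac{\psi_j\,y_j(P)}{\sqrt{H_j}}\qquad(P\in\Sigma)$$
differ from each other by $o(1)$. If $j\ge1$ and $\psi_j\ne0$, then $\tau(P)=o(H_j)$ for all $P\in\Sigma$.
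\end{lemma}
\begin{proof}
Write $\varphi_P=\sum_{j\ge0}\varphi_{P,j}\,y_j$, where the $\varphi_{P,j}$ are matrices over $\sR$. Since $\varphi_P=\theta p+o(1)$, we have $\varphi_{P,j}=o(1)$ for $j\ge1$, and \eqref{yj} gives
$$\varphi_{P,0}\,y_0(P)=\theta p(P)+o\big(\sqrt{\tau(P)}\big).$$
Let $\lambda(P)=\tau(P)+\sum_{j\ge1}\|\varphi_{P,j}\|^2H_j$. By \eqref{yj}, $|\varphi_P(P)|^2=O(\lambda(P))$. By Lemma \ref{pigeon}, we may assume that
$$\sqrt{\tau(P)/\lambda(P)}=\psi_0+o(1),\qquad\sqrt{H_j/\lambda(P)}\,\varphi_{P,j}=\psi_j+o(1),$$
where $\psi_0^2+\sum_{j\ge1}\|\psi_j\|^2=1$. We may also assume that the vectors $\varphi_P(P)/\sqrt{\lambda(P)}$, which are at distance $o(1)$ from $\Lambda$, differ by $o(1)$.

Let $j\ge1$. If $\psi_j\ne0$, then $\lambda(P)=o(H_j)$, because $\varphi_{P,j}=o(1)$. So $\tau(P)=o(H_j)$ and $|y_j(P)|^2=O(H_j)$. If $\psi_j=0$, then $|\varphi_{P,j}\,y_j(P)|^2=o(\lambda(P))$ by \eqref{yj}. In both cases, the $j$-th term of $\varphi_P(P)/\sqrt{\lambda(P)}$ is $\psi_jy_j(P)/\sqrt{H_j}+o(1)$.
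\end{proof}

\noindent
Let $I=\{j\ge0:\psi_j\ne0\}$ and $J=I\setminus\{0\}$. We first show that $\tau$ cannot range over many scales.

\begin{proposition}\label{vojta}
If $\psi_0\ne0$, the values of $\tau$ on $\Sigma$ lie in finitely many intervals of the form $[t,2t]$.
\end{proposition}
\begin{proof}
Otherwise, for every integer $m$, there are $P_1,\dots,P_m\in\Sigma$ such that the $\tau_i=\tau(P_i)$ satisfy $H=o(\tau_1)$ and $\tau_i=o(\tau_{i+1})$. Indeed, it suffices to pick them at regularly spaced positions in the internal list of the dyadic intervals met by $\tau$.

Let $X_i\subset V_0$ be the smallest variety over $\Omega^-_{\tau_i}$ containing $x_i=p(P_i)$. It has positive dimension, since $|x_i|^2=\tau_i-H$. As $p$ is \'etale on $V$ at $P_i$, the variety $X_i$ is the image of an irreducible subvariety of $V$ through $P_i$. By \eqref{free}, it is $\theta$-free.

For $j\in J$, let $Y_j$ be the smallest variety over $\Omega^-_{H_j}$ containing $u_j=(y_j(P_i))_{i\le m}$. The data $A'$, $V$, $G$ are defined over a field of finite transcendence degree $b$. Each $P_i$ is algebraic over this field and the coordinates of $x_i$, which lie in $\Omega^-_{H_j}$. So $\dim Y_j\le b$, whatever $m$ is. If $Y_j$ is a point, then $|u_j|^2=o(H_j)$, and we discard the index $j$.

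We fix $m>b|J|+\dim G^e$. Consider the point $z=((x_i),(u_j))$ of the variety $Z=\prod X_i\times\prod Y_j$, of dimension $N$, with the weights $T=((\tau_i),(H_j))$. Each weight is $o(\cdot)$ of the next one. Each factor, together with a finite linear projection, is defined over some $\Omega_h$ with $h\ge H$ and $h=o(T')$, where $T'$ is its weight. The corresponding component of $z$ is generic over $\Omega^-_{T'}$. In particular, $\pi$ is \'etale at $z$.

Let $q$ be the form of Lemma \ref{absorb} for $\ell_i=\psi_0\theta x_i+\sum_j\psi_ju_{j,i}$, and let $i$ and $c$ be given by that lemma. By Lemma \ref{relation}, $q_T(z)=o(1)$. Also $U_T(z)=O(1)$. Put $q_2=c|x_i|^2$. For a small real $\eta>0$ and an ample rational form $q_1$ close to $q+\eta U$, we have
$$q_1^N>Nq_1^{N-1}q_2\quad\text{on }Z,\qquad (q_1-q_2)_T(z)\le-c/2.$$

The canonical height of each factor is $o(\cdot)$ of its weight. With $\Pi$ as in \eqref{homog}, this gives
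$$\bar q_{1,T}^{\,N}\,\bar q_{2,T}=O\big(\bar U_T^{N+1}\big)=o(\Pi).$$
So, for $\kappa\ge0$,
$$(\bar q_{1,T}+\kappa)^{N+1}-(N+1)(\bar q_{1,T}+\kappa)^N\bar q_{2,T}\ \ge\ (N+1)\,\kappa\,\Pi\,(q_1^N-Nq_1^{N-1}q_2)-o(\Pi),$$
with an error term independent of $\kappa$. The right-hand side is positive for a suitable $\kappa=o(1)$.

Theorem \ref{siu} and Proposition \ref{machine}, applied to $q_1-q_2$, now yield a polynomial $F$ with $h(F)+\delta_1=o(k)$, whose index at $\pi(z)$ is at least a real $\sigma>0$. By Theorem \ref{product}, some component of $\pi(z)$, of weight $T'$, lies in a proper subvariety of bounded degree and of height $o(T')$. This subvariety is defined over $\Omega_{T'}^-$, which contradicts genericity.
\end{proof}

\subsection{The obstructing hypersurface}

If $0\in I$, Proposition \ref{vojta} and Lemma \ref{pigeon} allow us to assume that $\tau(P)=(1+o(1))T_0$ on $\Sigma$, for some $T_0\ge H$. For $j\in J$, let $T_j=H_j$. The weights $T=(T_j)_{j\in I}$ no longer depend on $P$. We will construct a single polynomial which vanishes to high order at all the points of $\Sigma$.

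Let $Q\in\Sigma$ be a point, to be chosen shortly. We define
$$X_0=p(V-Q),\qquad X_j=(p,y_j)(V-Q)\quad(j\in J),\qquad Z=\prod_{j\in I}X_j.$$
Each $X_j$ has dimension $a$ and is defined over $\Omega_{T_j}$. For $j\in J$, we write its points as $x_j=(x_j',x_j'')$, with $x'_j\in G$. Consider the form
$$q=\Big|\psi_0\theta x_0+\sum_{j\in J}\psi_jx_j''\Big|^2+\sum_{j\in J}|x'_j|^2.$$
For $P\in\Sigma$, let $z(P)\in\prod_{j\in I} X_j(\Omega_{T_j})$ be the diagonal image of $P-Q$. Both assertions of Lemma \ref{relation} together give
\begin{equation}\label{small}
q_T(z(P))=o(1)\qquad(P\in\Sigma).
\end{equation}
Let $i=\min I$, and let $q_i$ be the restriction of $q$ to the factor of index $i$.

\begin{lemma}\label{lowest}
We can choose $Q$ so that $T_i=O(\mu(q_i,X_i))$. Moreover, $q_i^a\cdot X_i>0$.
\end{lemma}
\begin{proof}
Let $\theta_i=\psi_0\theta p$ if $i=0$, and $\theta_i=(p,\psi_iy_i)$ otherwise. Then $q_i$ pulls back to $|\theta_ix|^2$ on $A'$. Since $\theta p$ factors through $\theta_i$, the variety $V$ is $\theta_i$-free. This gives the second assertion.

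Let $\beta:A'\to A''$ be the quotient by the largest abelian subvariety killed by $\theta_i$. As $\Sigma$ is dense, we can choose $Q$ so that Proposition \ref{gap} applies to $\beta(V)$ and $\beta(Q)$. If the first assertion fails, there is $\mu=o(T_i)$ with $\mu>\mu(q_i,X_i)$. The proposition shows that $1=O(\mu)$ and that the pair $(A'',\beta(V-Q))$ is defined over $\Omega_\mu$.

\medskip
\noindent
{\it Case 1.} Suppose that $i=0$, so that $\beta=p$. By \eqref{minimal}, $H=O(\mu)$. Then both $V_0$ and $V_0-p(Q)$ are defined over $\Omega_\mu$. Since $V_0$ has a finite stabilizer, $p(Q)\in G(\Omega_\mu)$. So $\tau(Q)=O(\mu)=o(T_0)$, which is absurd.

\medskip
\noindent
{\it Case 2.} Suppose that $i\ge1$. Expand the entries of $\psi_i$ in a basis of their span over $\QQ$. We find a non-zero integer combination $y$ of the components of $y_i$ such that $(p,y)$ factors through $\beta$. So $W=(p,y)(V-Q)$ is defined over $\Omega_t$, where $t=\mu+\tau(Q)=o(H_i)$. Now $0\in V$ lies above $V_0^\circ$. Hence the point $-(p,y)(Q)$ of $W$ lies in a finite fibre over $-p(Q)$, and it is defined over $\Omega_t$. Translating $W$, we get $y\in\cH_t$. This contradicts the definition of $H_i$.
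\end{proof}

If $I=\{i\}$, the lemma contradicts \eqref{small}, because $\Sigma$ is dense: in the proof above, we may take $\mu=\max_Pq_i(z(P))$. So we assume that $|I|\ge2$. Let $N=a|I|$ and $\Pi=\prod_{j\in I}T_j^{-a}$. The positivity of the lowest factor spreads to the whole product.

\begin{lemma}\label{positive}
There is a real $c>0$ such that $\bar q_T^{\,N+1}\cdot Z\ge c\,\Pi$.
\end{lemma}
\begin{proof}
Write $q=q^0+\sum_{j>i}D_j$, where $D_j=|x'_j|^2$ and $q^0\ge0$. By nefness,
$$\bar q_T^{\,N+1}\cdot Z\ \ge\ (\bar q^0_T)^{a+1}\prod_{j>i}(\bar D_j/T_j)^a\cdot Z.$$
For $j>i$, the set $\{x_j'=0\}$ is finite in $X_j$ and contains $0$. So we can find $a$ hyperplane sections of $G$ through $0$, defined over $\Omega_H$, whose pull-backs meet properly on $X_j$. Each of their equations $\ell$ satisfies $\sum_vn_v\log\sup\|\ell\|_v=O(H)$.

We remove the factors $\bar D_j$ one at a time, cutting the cycle by the corresponding section. By the induction formula for arithmetic intersections, each step subtracts the integrals of $\log\|\ell\|_v$ against positive measures, whose mass is the geometric intersection number of the remaining bundles. All the cycles involved are products, so \eqref{homog} shows that we lose at most $O(\Pi H/T_j)=o(\Pi)$ at each step.

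We end with the product of $X_i$ by an effective zero-cycle containing $0$. By nefness, we may keep only $X_i\times\{0\}$, where $q^0$ restricts to $q_i$. Thus
$$\bar q_T^{\,N+1}\cdot Z\ \ge\ \Pi\,T_i^{-1}\,\big(\bar q_i^{\,a+1}\cdot X_i\big)-o(\Pi).$$
We conclude by \eqref{zhang} and Lemma \ref{lowest}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{precise}]
By Lemma \ref{positive} and \eqref{homog}, there is a real $\kappa_0>0$ such that, for every rational form $q'$ with $q\le q'\le q+U$,
$$(\bar q'_T)^{N+1}\cdot Z>(N+1)\,\kappa_0\,(q'_T)^N\cdot Z.$$
The maximum of $U_T(z(P))$ on $\Sigma$ is $O(1)$. So by \eqref{small}, we can choose $q'$ close enough to $q$ that $q'_T(z(P))\le\kappa_0/2$ for all $P\in\Sigma$.

Choose finite linear projections $\pi_j$ of the $X_j$ over $\Omega_{T_j}$. After removing a proper closed subset of $V$, we may assume that $\pi$ is \'etale at every $z(P)$. By Theorem \ref{siu}, Proposition \ref{machine} applies to $q'$ with $\kappa=-\kappa_0$. It gives a polynomial $F$ whose index is $o(1)$ at none of the points $\pi(z(P))$. The least of these indices is attained, so they are all at least a real $\sigma>0$.

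By Theorem \ref{product}, these points lie in finitely many proper product subvarieties of bounded degree. Each map $V\to X_j\to\PP^a$ is surjective. So $\Sigma$ lies in a proper closed subset of $V$. This contradiction proves the theorem over $\Qb$.

Finally, consider a counterexample over another algebraically closed field of characteristic $0$, for the constant just found. It involves finitely many points $\gamma+b$, with $\gamma\in\Gamma$ and $b\in A_d^{[r]}$. Fix the integer relations which show that the $\gamma$ span a group of rank at most $\rho$. Fix also the expressions of the equations of the subgroups in terms of endomorphisms of size at most $d$. Only abelian subvarieties $B$ of degree at most $c$ occur in the statement, so the existence of such a configuration is a first-order sentence in the language of fields. It would then hold over $\Qb$, which we have excluded.
\end{proof}

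\begin{proof}[Proof of Corollary \ref{elliptic}]
Embed $E$ as a plane cubic. Then $\deg E^g=3^gg!$, and the elementary matrices have size at most $\deg E^g$. We apply Theorem \ref{main} with $\Gamma=0$ and $r=\dim X+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
Let $B$ be generated by $C-C$. It is the neutral component of the kernel of an endomorphism $\beta$. We can choose $\beta$ of size bounded in terms of $g$ and $d$, as one sees by applying Poincar\'e's theorem in an ultraproduct. Enlarging $d$, we assume that $\beta\in R_d$. Fix $P_0\in C$, and let $\Gamma$ be the division hull of $\End(A)P_0$. Its rank is at most $4g^2$.

Let $P\in C$ lie in one of the subgroups $K$ defining $A_d^{[2]}$. Then $C\subset K+B$, so $K+B=A$. Hence there are $\alpha\in\End(A)$ and $n\ge1$ with $\alpha(A)\subset K$, $\alpha(B)=0$ and $(n-\alpha)(A)\subset B$. We obtain
$$nP=\alpha(P_0)+(n-\alpha)(P)\ \in\ \Gamma+(K\cap\ker\beta).$$
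So $P\in\Gamma+A_d^{[r]}$, with $r=2+\codim B$. A coset containing $C$ has codimension at most $r-2$, so $C^{(r)}=C$. Theorem \ref{main} gives the result.
\end{proof}

\subsection{Optimality}

Both occurrences of $c$ in Theorem \ref{main} must depend on $d$. Let $X$ be irreducible of positive dimension, with a torsion point in $X^{(r)}$, and pull it back as in \cite{GM}. The variety $[n]^{-1}X$ has degree $n^{2\codim X}\deg X$. It contains at least $n^{2g}$ non-anomalous torsion points, and infinitely many non-anomalous points of height $O(n^{-2})$. The codimension cannot be lowered in Corollary \ref{curves} either, since a curve in $E^2$ meets the subgroups of codimension one in an infinite set.

Three questions are left open. First, our constant is not effective, and we do not know whether it can grow with the degree as slowly as in Theorem \ref{GM}. Second, we cannot replace $A_d^{[r]}$ by $A^{[r]}$ when $\End(A)$ has no small generators, because Proposition \ref{gap} requires $\theta$ to extend to a family. Third, the theorem says nothing about anomalous points, so it is not a uniform form of the full Zilber--Pink conjecture when $\dim X\ge2$. A test case is to bound uniformly the number of points of one curve which have a multiple on another, whose finiteness is studied in \cite{BDK}.

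\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, {\it Some topics in differential algebraic geometry I: analytic subgroups of algebraic groups}, Amer. J. Math. 94 (1972), 1195--1204.

\bibitem{BCGT} F. Barroero, L. Capuano, T. Ge and F. Tropeano, {\it Degeneracy loci and unlikely intersections in abelian schemes}, arXiv:2610.06518.

\bibitem{BDK} F. Barroero, G. Dill and L. K\"uhne, {\it Intersecting a curve in an abelian variety with multiples of another curve}, arXiv:2610.10212.

\bibitem{BMZ} E. Bombieri, D. Masser and U. Zannier, {\it Intersecting a curve with algebraic subgroups of multiplicative groups}, Int. Math. Res. Not. (1999), 1119--1140.

\bibitem{CVV} S. Checcoli, F. Veneziano and E. Viada, {\it On torsion anomalous intersections}, arXiv:1204.1435.

\bibitem{DGH} V. Dimitrov, Z. Gao and P. Habegger, {\it Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021), 237--298.

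\bibitem{DP} N. Dogra and S. Pandit, {\it A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.

\bibitem{Ev} J.-H. Evertse, {\it An explicit version of Faltings' product theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995), 215--248.

\bibitem{Fa} G. Faltings, {\it Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991), 549--576.

\bibitem{GM} A. Galateau and C. Mart\'inez, {\it A bound for the torsion on subvarieties of abelian varieties}, arXiv preprint, 2017.

\bibitem{GGK} Z. Gao, T. Ge and L. K\"uhne, {\it The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem{Ge} T. Ge, {\it Uniform Mordell--Lang plus Bogomolov}, arXiv:2202.02497.

\bibitem{Ha} P. Habegger, {\it Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension}, Invent. Math. 176 (2009), 405--447.

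\bibitem{HP} P. Habegger and J. Pila, {\it O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 813--858.

\bibitem{Hu} N. Hultberg, {\it New gap principle for semiabelian varieties using globally valued fields}, arXiv:2601.04972.

\bibitem{Ku} L. K\"uhne, {\it Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem{OAI} OpenAI, {\it The abelian Zilber--Pink conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Pi} R. Pink, {\it A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, manuscript, 2005.

\bibitem{Ra} M. Raynaud, {\it Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion}, Arithmetic and geometry I, Progr. Math. 35 (1983), 327--352.

\bibitem{Re} G. R\'emond, {\it Intersection de sous-groupes et de sous-vari\'et\'es III}, Comment. Math. Helv. 84 (2009), 835--863.

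\bibitem{St} M. Stoll, {\it Uniform bounds for the number of rational points on hyperelliptic curves of small Mordell--Weil rank}, J. Eur. Math. Soc. 21 (2019), 923--956.

\bibitem{Ul} E. Ullmo, {\it Positivit\'e et discr\'etion des points alg\'ebriques des courbes}, Ann. of Math. 147 (1998), 167--179.

\bibitem{Vi} E. Viada, {\it Nondense subsets of varieties in a power of an elliptic curve}, Int. Math. Res. Not. (2009), 1213--1246.

\bibitem{Vo} P. Vojta, {\it Siegel's theorem in the compact case}, Ann. of Math. 133 (1991), 509--548.

\bibitem{Yu} X. Yuan, {\it Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008), 603--649.

\bibitem{YZ} X. Yuan and S.-W. Zhang, {\it Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem{Zh95} S.-W. Zhang, {\it Small points and adelic metrics}, J. Algebraic Geom. 4 (1995), 281--300.

\bibitem{Zh98} S.-W. Zhang, {\it Equidistribution of small points on abelian varieties}, Ann. of Math. 147 (1998), 159--165.

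\bibitem{Zi} B. Zilber, {\it Exponential sums equations and the Schanuel conjecture}, J. London Math. Soc. 65 (2002), 27--44.

\end{thebibliography}

\end{document}
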